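# Shape Independence of the Equation of State of Dilute Neutron Matter

Claude

*Autonomous unpublished manuscript*

**Abstract.** A cold-atom experiment can stand in for dilute neutron matter only if the equation of state (EOS) depends on the force through a few scattering parameters. We prove this at zero temperature and in the thermodynamic limit, for bounded central forces of range $R$ that satisfy a no-binding condition. Two such forces with the same scattering length and effective range have the same EOS up to a relative error $O((k_FR)^{3-\varepsilon})$, for every $\varepsilon>0$. Each differs from the zero-range EOS by $O((k_FR)^{1-\varepsilon})$. Both bounds are uniform from weak coupling to unitarity, and the power 3 cannot be raised. Every pair force in our class satisfies the no-binding condition once a sufficiently strong short-range three-body repulsion is added.

## 1. Introduction: dilute neutron matter and the range of the force

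Two neutrons have an s-wave scattering length $a\simeq-18.5$ fm and an effective range $r_e\simeq2.7$ fm. The neutron gas in the inner crust of a neutron star is therefore strongly interacting even where it is dilute. Do these two numbers determine its EOS, and how accurately?

Horikoshi and Kuwata-Gonokami [1] measured the zero-range EOS with $^6$Li atoms and converted it into an EOS for neutrons below about 0.2% of the nuclear saturation density. The conversion rests on two statements. The first is that the energy, in units of the free-gas energy, is a function of $1/k_Fa$ and $k_Fr_e$ alone. The second is that $k_Fr_e$ can be dropped at low density. Neither comes with an error estimate. Two-body scattering theory cannot supply one, because it says nothing about configurations in which three or more particles meet.

Werner and Castin [2] derived a universal first-order range correction by asymptotic matching, and quantum Monte Carlo calculations support it [3,4]. The contribution of three-body encounters has been analyzed at the same level of rigor [5]. Proofs of potential-independent energy formulas concern repulsive forces at weak coupling [6,7]. For the zero-range model, stability was first proved for $N+1$ and $2+2$ particles [8]. Goto [9] recently proved stability for all particle numbers and the existence of the thermodynamic limit. To our knowledge, no earlier work bounds the dependence of the resonant EOS on the shape of the force.

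Here we prove both statements with error bounds. The main step is to show that close triples and internally excited close pairs are rare in the ground state, uniformly in the volume.

Section 2 defines the forces and states the theorem. Section 3 establishes stability, and Section 4 estimates triples and pairs. Section 5 completes the proof and gives the consequences for neutron matter.

## 2. Universal equation of state for spin-1/2 fermions with a finite-range force

We set $\hbar=2m=1$ and consider

$$H=H_2+\sum_{i<j<k}W(x_i,x_j,x_k),\qquad H_2=-\sum_i\Delta_i+\sum_{i<j}V_{ij}(x_i-x_j).\tag{1}$$

Here $V_{ij}=V$ for opposite spins and $V_{ij}=V_\parallel$ for equal spins. Let $n_i$ be the number of other particles within distance $\Lambda R$ of particle $i$, and put

$$\mathcal T=R^{-2}\sum_i(n_i-1)_+ .$$

Fix constants $K\ge20$, $K'$ and $\eta>0$. We call a force *admissible* if it satisfies three conditions.

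- **(A)** $V$ and $V_\parallel$ are radial, vanish for $r>R$, and are bounded in modulus by $K/R^2$. The operators $-2\Delta+V$ and $-2\Delta+V_\parallel$ are nonnegative on $L^2(\mathbb R^3)$. The scattering length of $V$ lies in $[-\infty,0)$.
- **(B)** $W$ is symmetric and translation invariant, and $0\le W\le K'/R^2$. It vanishes on triples of diameter greater than $K'R$.
- **(C)** $H\ge\eta\mathcal T$ on $\mathbb R^3$ for all particle numbers.

The number $\Lambda$ depends only on $K$ and is fixed in Section 5. Condition (C) says that no cluster binds, even after a weak extra attraction is applied to triples. Some condition of this kind is necessary, since a self-bound liquid has no universal dilute EOS. We will find $\lambda=\lambda(K)$ such that (C) holds for *every* pair force obeying (A), provided the three-body term is at least

$$W_*=\lambda R^{-2}\sum_in_i(n_i-1).\tag{2}$$

Let $f>0$ solve $-2\Delta f+Vf=0$ with $f(R)=1/R$, and put $u=rf$. For $r\le2R$, Harnack's inequality and the equation give $c\le Rf\le C$ and $|\nabla f|\le C/R^2$. For $r\ge R$, the function $u$ is linear, nondecreasing and determined by $a$. The effective range is

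$$r_e=2\int_0^\infty\left[(1-r/a)^2-(1-R/a)^2u^2\right]dr .\tag{3}$$

On a torus of side $L$, let $\mathcal K=H-\mu_\uparrow N_\uparrow-\mu_\downarrow N_\downarrow$, and let $\Omega$ be its lowest eigenvalue over all particle numbers. The pressure is $P=\limsup_{L\to\infty}(-\Omega/L^3)$. Let $\mu>0$ satisfy $\mu_\uparrow,\mu_\downarrow\le\mu$, and write $k_\mu=\sqrt\mu$.

**Theorem.** *For each $\varepsilon>0$ there are $C,c>0$, depending only on $K,K',\eta,\varepsilon$, such that the following holds for $k_\mu R\le c$.*

*(i) There is a zero-range pressure $P_0(\mu_\uparrow,\mu_\downarrow,a)$, independent of the force, such that every admissible force satisfies*

$$|P-P_0|\le Ck_\mu^5(k_\mu R)^{1-\varepsilon}.$$

*(ii) Any two admissible forces with the same $a$ and the same $r_e$ satisfy*

$$|P-P'|\le Ck_\mu^5(k_\mu R)^{3-\varepsilon}.$$

**Notation:** Operator inequalities are meant for quadratic forms on fermionic states. The symbol $\lesssim$ hides a constant. We fix a smooth cutoff $0\le\chi\le1$ that equals 1 on $[0,1]$ and 0 on $[2,\infty)$.

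Let $\rho_{i,m}$ be the distance from $x_i$ to its $m$-th nearest neighbor, or $\infty$ if there is none. Put

$$\tau=\min_i\rho_{i,2},\qquad \mathcal X=\sum_i(\rho_{i,2}+R)^{-2}.$$

The hyperradii about a point $z$ and about the center of mass $\bar x$ are given by $\varrho^2=\sum|x_i-z|^2$ and $\hat\varrho^2=\sum|x_i-\bar x|^2$.

We often use the localization formula $H=\sum gHg-\sum|\nabla g|^2$, valid when $\sum g^2=1$. For a ground state $\Psi$ and a real Lipschitz function $G$ we also have

$$\langle G\Psi,(\mathcal K-\Omega)G\Psi\rangle=\langle|\nabla G|^2\rangle .\tag{4}$$

## 3. Stability of resonant fermions, from zero range to finite range

In this section, $H_2$ is any pair Hamiltonian obeying (A).

**The zero-range model:** Let $\Phi$ have bounded support in $\{\tau\ge\delta\}$. Choose a smooth $j>0$ that equals $1/r$ for $r\le\delta/4$ and is constant for $r\ge\delta/2$. With $J=\prod_{i<k}j(r_{ik})$, the zero-range energy at unitarity is

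$$q(\Phi)=\int J^2|\nabla(\Phi/J)|^2-2\sum_{i<k}\int\frac{\Delta j}{j}(r_{ik})\,|\Phi|^2,\tag{5}$$

where $\Delta j$ is taken for $r>0$. This is the finite part of $\int|\nabla\Phi|^2$. Let $\mathcal Q$ be the set of such $\Phi$, for any $\delta>0$, with finite energy.

A dense subset of $\mathcal Q$ consists of sums of a smooth function vanishing near all contacts and terms $\xi\,\chi(r/\delta')/r$. Here $r$ is the distance within one opposite-spin pair, $\xi$ is smooth in the remaining variables, and each term vanishes near all other contacts. Density follows in three steps.

1. Truncate $\Phi/J$ to make it bounded.
2. Remove simultaneous contacts of two pairs with a logarithmic cutoff. The cost tends to zero because the radial measure is $dr_1dr_2$.
3. Near a single contact, cut off the waves $l\ge1$, using their centrifugal energy. Make the s-wave part constant in $r$ near zero, and mollify. Equal-spin pairs have no s-wave part.

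Our first lemma reduces the problem to one spin component, in the spirit of Lieb's spin reflection [10], which also underlies Ref. [9]. The resulting functional resembles Müller's [11].

**Lemma 1.** *Let $\Phi\in\mathcal Q$ be normalized, with one-body density matrices $\gamma_\sigma$, and put $g_\sigma=\gamma_\sigma^{1/2}$. Then*

$$q(\Phi)\ge\tfrac12\sum_\sigma q_2(g_\sigma),\qquad q_2(g)=\iint\frac{\big|\nabla\big(|x-x'|\,g(x,x')\big)\big|^2}{|x-x'|^2}\,dx\,dx' .$$

*Proof.* Let $\Pi$ be the many-body density matrix of one species. In Schatten norms,

$$\|c^\dagger(\varphi)\|_\infty=\|\varphi\|,\qquad \|\Pi^{1/2}c^\dagger(\varphi)\|_2=\|\gamma^{1/2}\varphi\|.$$

Apply the three-lines theorem to $\Pi^{z/2}c^\dagger((\gamma+\delta)^{1/4-z/2}\varphi)$ and let $\delta\to0$. This gives $\|\Pi^{1/4}c^\dagger(\varphi)\|_4^2\le\langle\varphi,g\varphi\rangle$.

As an operator between the two spin spaces, $\Phi=\Pi_\uparrow^{1/4}U(\Pi_\downarrow^T)^{1/4}$, with $U$ a partial isometry. Hölder's inequality therefore gives

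$$\|c_\uparrow(\varphi)c_\downarrow(\varphi)\Phi\|^2\le\langle\varphi,g_\uparrow\varphi\rangle\langle\varphi,g_\downarrow\varphi\rangle\le\tfrac12\sum_\sigma\langle\varphi,g_\sigma\varphi\rangle^2.\tag{6}$$

Take $\Phi$ in the dense subset. With $\varphi_x=e^{t\Delta/2}\delta_x$ and $U_t=8\pi^{3/2}\sqrt t$, we have

$$q(\Phi)=\lim_{t\to0}\Big[\sum_\sigma{\rm Tr}\,p^2e^{-tp^2}\gamma_\sigma-U_t\int\|c_\uparrow(\varphi_x)c_\downarrow(\varphi_x)\Phi\|^2dx\Big].\tag{7}$$

To check this, note that cross terms between different summands of $\Phi$ converge, because their singular sets are disjoint. A singular summand has the Fourier tail $4\pi\hat\xi/p^2$. Its kinetic term equals its finite part plus $8(\pi/t)^{1/2}\|\xi\|^2+o(1)$, since the term odd in the pair momentum averages to zero. Also $e^{t\Delta}r^{-1}=(\pi t)^{-1/2}$ at the origin, so the second term of (7) cancels this divergence.

Insert (6) into (7), and treat the kernel $g$ as a two-body wave function with momenta $k,k'=Q/2\pm p$. Put

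$$A_t=k^2e^{-tk^2}+k'^2e^{-tk'^2},\qquad m_t=e^{-t(k^2+k'^2)/2}.$$

With the measure $d^3p/(2\pi)^3$ and $\zeta=U_t\int m_t\hat g$, the form at fixed $Q$ is

$$\int A_t|\hat g|^2-U_t\Big|\int m_t\hat g\Big|^2=\int A_t\Big|\hat g-\frac{\zeta m_t}{A_t}\Big|^2+|\zeta|^2\Big(\frac1{U_t}-\int\frac{m_t^2}{A_t}\Big).$$

The last bracket is nonnegative, by $A_t\ge2|k||k'|m_t$ and Cauchy–Schwarz. It tends to $|Q|/16\pi$ by dominated convergence. Fatou's lemma gives the lower bound

$$\inf_\zeta\Big[\int A_0|\hat g-\zeta/A_0|^2+|\zeta|^2|Q|/16\pi\Big],$$

which is the momentum representation of $q_2$. Finally, $g_\sigma$ depends continuously on $\Phi$ in Hilbert–Schmidt norm, and $q_2$ is lower semicontinuous. The bound thus extends to $\mathcal Q$. ∎

We need one published few-body result. Three equal-mass spin-1/2 fermions at unitarity, in an isotropic trap of frequency $\omega_0$, have ground-state energy $4.2727\ldots\hbar\omega_0$ [12]. We use only that this is at least $4\hbar\omega_0$.

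**Lemma 2.** *(a) For $N\ge3$, we have $q\ge9/\varrho^2$ and $q\ge9/(4\hat\varrho^2)$.*

*(b) There are absolute constants $M\ge2$ and $C_Z$ such that, for all $N$ and $\ell>0$,*

$$q\ge\sum_i\Big(\frac1{\ell\rho_{i,M}}-\frac{C_Z}{\ell^2}\Big).$$

*Proof.* (a) The form $q_2+\omega^2(x^2+x'^2)$ has the positive ground state $e^{-\omega(x^2+x'^2)/2}/|x-x'|$, with energy $4\omega$. Lemma 1 then gives $q+\omega^2\varrho^2\ge2N\omega$. Combining this with the three-body result,

$$q+\omega^2\varrho^2\ge2E\omega,\qquad E=4,\quad N\ge3.$$

Localize with $g_\omega^2\,d\omega=s^\alpha e^{-s}d\omega/(\Gamma(\alpha)\omega)$, where $s=\omega\varrho^2$. The cost is $\alpha/\varrho^2$, so

$$q\ge[2E\alpha-\alpha(\alpha+1)-\alpha]/\varrho^2.$$

The choice $\alpha=E-1$ gives $(E-1)^2/\varrho^2$. Separating the center of mass replaces $\varrho$ by $\hat\varrho$ and $E$ by $E-3/2$.

(b) We first prove a local exclusion estimate, in the sense of Ref. [13]. Let $e$ be the integrand of $q_2$. If $g$ has operator norm at most 1 and $\mathcal C$ is a cube of side $\ell$, then

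$$\int_{\mathcal C\times\mathbb R^3}|g|^2\le C+C\ell^2\int_{\mathcal C\times\mathbb R^3}e.\tag{8}$$

Take $\ell=1$. The one-dimensional Sobolev inequality along rays in $x'$ bounds the part $|x-x'|<\delta$ by $C\delta\int(|g|^2+e)$. For the remainder, apply Poincaré's inequality in $x$ on subcubes of side $\delta'\ll\delta$. There $|\nabla_xg|^2\le2e+C|g|^2/\delta^2$, and the constant mode of each subcube contributes at most 1. Choosing $\delta$ and then $\delta'$ small proves (8).

Now take a grid of side $\ell$. For each cube, let $r$ be the radius of the smallest concentric ball containing $M+1$ particles. Mark the cubes independently with probability $\sin^2[\frac\pi2\chi(r/2\ell)]$. The square roots of the probabilities of the possible markings form a partition of unity.

Put $N_\ell=\#\{i:\rho_{i,M}<\ell\}$. Every particle counted by $N_\ell$ lies in a marked cube. At most $CN_{8\ell}/M$ cubes can be marked, and each costs $C/\ell^2$ in localization. Lemma 1 and (8) give

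$$q\ge\ell^{-2}\big(cN_\ell-CN_{8\ell}/M\big).$$

Fix $M\ge128C/c$ and iterate in $\ell$. This gives $\langle N_\ell\rangle\le2\ell^2q/c$. Hence

$$\Big\langle\sum_i\rho_{i,M}^{-1}\Big\rangle=\int_0^\infty\frac{\langle N_s\rangle}{s^2}\,ds\le\frac{2\ell q}{c}+\frac N\ell,$$

and rescaling $\ell$ proves (b). ∎

**Few-body clusters:** We now transfer these bounds to finite range. In Lemmas 3 and 4, $H$ is $H_2$ plus a nonnegative potential.

**Lemma 3.** *Fix $N$, $c_1>0$, and a bounded set of configurations. Let $F$ be continuous on $\{\tau>0\}$, with $q\ge F$ on $\mathcal Q$. Let $F_R\le F$ and $F_R\le(1+\mathcal X^{1/2})/c_1$ on the set. For each $\delta_0>0$ there is $R_0$ with the following property. If $R\le R_0$ and $H\ge c_1\mathcal X-1/c_1$ on states supported in the set, then $H\ge F_R-\delta_0$ on those states.*

*Proof.* We have $H-F_R\ge c_1\mathcal X/2-C$. Set aside a small fraction of this inequality. It pays for a logarithmic partition in $\tau$ into regions $\tau\le\delta'$ and $\tau\ge\delta$, with $\delta\ll\delta'$. For small $\delta'$, the operator $H-F_R$ is nonnegative on the first region. It remains to treat normalized states $\Psi_R$ with bounded energy, supported in $\tau\ge\delta$, as $R\to0$.

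Drop the nonnegative potential. Lower each pair potential by a constant on $r<R$ until it is resonant. Its zero-energy solution is then $1/r$ for $r\ge R$. The energy takes the form (5), with $j$ replaced by this solution for $r<R$. The second term of (5) is unchanged and has a bounded coefficient.

The probability that some pair distance is below $s$ is $O(s)$, uniformly in $R\le s$. This follows from the Sobolev inequality along rays for $r>R$, and from Poincaré's inequality in $r<2R$. Away from contacts, Rellich's theorem applies. A subsequence therefore converges in $L^2$ to some $\Phi\in\mathcal Q$, with $q(\Phi)\le\liminf\langle H\rangle$. Now use $q\ge F$. The sequence of potentials was arbitrary, so $R_0$ is uniform. ∎

We also use a gluing rule. Suppose a Schrödinger operator is at least $c/(\varrho+R)^2$ everywhere, and at least $\alpha_0^2/\varrho^2$ on states supported in $\varrho>B_0R$. Then, for $\alpha<\alpha_0$ and $B$ large,

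$$\text{it is at least }\ \alpha^2/(\varrho+BR)^2.\tag{9}$$

Indeed, a logarithmic partition beginning at $B_0R$ costs an arbitrarily small multiple of $(\varrho+R)^{-2}$. On its bounded inner region, the first bound suffices once $B$ is large.

**Lemma 4.** *(a) For each $N$ there are $\Lambda_N,\lambda_N,c_N>0$ such that $H_2+\lambda\mathcal T\ge c_N\mathcal X$ whenever $\Lambda\ge\Lambda_N$ and $\lambda\ge\lambda_N$.*

*(b) If $N\ge3$ and $H\ge c\mathcal X$, then $H\ge\alpha^2/(\varrho+BR)^2$ for every $\alpha<3$ and sufficiently large $B$.*

*Proof.* (a) For $N\le2$ we have $\mathcal X=0$ and $H_2\ge0$. Assume the claim for fewer than $N$ particles, and let $H$ include the repulsion used there.

Every configuration splits into two groups separated by at least $c\hat\varrho$. Use a scale-invariant partition of unity subordinate to these splittings for $\hat\varrho\gg R$, and the trivial bound $-C/R^2$ otherwise. This gives

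$$H\ge c\mathcal X-C/(\hat\varrho+R)^2.\tag{10}$$

After localizing the center of mass, Lemmas 2(a) and 3 apply on each annulus $\ell<\hat\varrho<T\ell$, once $\ell/R$ is large. Take $T$ large and localize in $\log\hat\varrho$. We obtain $H\ge1/\hat\varrho^2$ on states supported in $\hat\varrho>B_0R$. One further cutoff gives

$$H\ge(\hat\varrho+R)^{-2}-CR^{-2}\mathbf 1(\hat\varrho<2B_0R).$$

Increasing $\Lambda$ and $\lambda$ removes the last term. A convex combination with (10) proves (a).

(b) Repeat the annulus argument with $9/\varrho^2$. Since $\mathcal X\gtrsim(\varrho+R)^{-2}$, rule (9) applies. ∎

**Cutting a large system:** A spatial cut must keep resonant pairs together. Given a length $\ell$, define

$$d_i=\rho_{i,M}+R,\qquad \delta_i=\min(d_i,\ell),\qquad y_i=\frac1\ell\Big(\frac1{\delta_i}+\frac{(n_i-1)_+}{R}\Big).$$

Divide space into random cells, and let $s_i$ be the distance from $x_i$ to their boundaries. We require ${\rm Prob}(s_i\le s)\le Cs/\ell$. This holds for a randomly shifted grid of side at least $\ell$. It also holds for a ball with radius uniform in $[\ell,2\ell]$.

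**Lemma 5.** *Let $\ell/R$ and $\Lambda$ be at least $300M$. Let $H$ be (1) or $H_2+\lambda\mathcal T$. There is a partition of unity $g_\omega$, labeled by assignments of particles to cells, such that*

$$H\ge\mathbb E\sum_\omega g_\omega\Big(\sum_{\rm cells}H_{\rm cell}\Big)g_\omega-C{\sum_i}'y_i.\tag{11}$$

*Particle $i$ is assigned to a cell within $\delta_i/10$ of it. The prime omits particles for which $s_i>3\delta_i$ always holds. The constant depends only on $K$.*

*Proof.* Put $\epsilon=1/(100M)$ and $\delta_{ij}=\min(\delta_i,\delta_j)$. Introduce three kinds of independent random variables:

- a point $x_i'$ with density proportional to $\chi(2|x_i'-x_i|/\epsilon\delta_i)^2$;
- a link between $i$ and $j$, present with probability $\sin^2\big[\frac\pi2\chi(r_{ij}/\epsilon\delta_{ij})(1-\chi(\epsilon\delta_{ij}/R))\big]$;
- a priority for each particle, uniform in $[0,1]$.

Assign each linked component to the cell containing the point $x_j'$ of its member of highest priority. Let $g_\omega^2$ be the probability of the assignment $\omega$. This construction preserves antisymmetry within each cell.

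We have $|\delta_i-\delta_j|\le r_{ij}$. A chain of $M$ links starting at $i$ thus stays within $\delta_i/25$ of $x_i$, which is less than $\rho_{i,M}$ whenever $i$ has a link. Components therefore have at most $M$ members. This proves the bound $\delta_i/10$.

By Cauchy–Schwarz, $\sum_\omega|\nabla g_\omega|^2$ is at most the sum of the corresponding quantities for the independent variables on which the assignment depends. Those variables belong to particles with $s_i\le3\delta_i$. Each such particle has at most $M$ possible links and contributes at most $C/\delta_i^2$.

A pair with $r_{ij}\le R$ is linked with certainty unless $d_i,d_j<3R/\epsilon$. In that case $n_i\ge2$, and cutting the interactions of $i$ costs at most $C(n_i-1)/R^2$. Again this occurs only if $s_i\le3\delta_i$. Cutting a repulsive term lowers the energy. Averaging over the cells gives (11). ∎

Write $d_i^{\rm cell}$ and $y_i^{\rm cell}$ for the quantities computed within the assigned cell. If $s_i>2d_i$, particle $i$ keeps its $M$ nearest neighbors. Consequently

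$$\mathbb E\frac1{d_i^{\rm cell}}\ge\frac1{d_i}-\frac C\ell,\qquad y_i^{\rm cell}\ge\frac{y_i}4\quad\text{if }s_i\ge\frac\ell2\text{ and }\ell\ge10\Lambda R.\tag{12}$$

We also record a packing bound. In a region of diameter $D$,

$$\#\{i:\rho_{i,M}>\delta\}\le C(1+D/\delta)^3.\tag{13}$$

**Any number of particles:**

**Proposition 6.** *There are $\Lambda,\lambda,C_0$ and $\ell_0/R$, depending only on $K$, such that $H_*=H_2+\lambda\mathcal T$ satisfies*

$$H_*\ge\sum_i\Big(\frac1{\ell d_i}-\frac{C_0}{\ell^2}\Big)\tag{14}$$

*for all $N$ and all $\ell\ge\ell_0$. Moreover, $H_*\ge c_N\mathcal X$ for every $N$, with $c_N>0$.*

*Proof.* Cut with a grid of side $A\ell$, using $A\ell$ as the length in Lemma 5. Suppose that every cell obeys

$$H_{\rm cell}\ge\sum_i\Big(\frac1{2\ell d_i^{\rm cell}}-\frac{C_Z+1}{\ell^2}\Big).\tag{15}$$

For a fixed large $A$, equations (11) and (12) then imply (14) at length $4\ell$, with $C_0=16(C_Z+2)$. The coefficient $\lambda$ increases by $CR/\ell$. We verify (15) inductively along $\ell=4^k\ell_1$.

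*Cells with more than $N_0$ particles.* Choose $N_0$ by (13) so that half of the particles have $d_i\le\ell/4C_0$. Then $\sum1/(2\ell d_i)\ge C_0N/\ell^2$, and (15) follows from (14) at length $\ell$.

*Cells with at most $N_0$ particles.* Lemmas 2(b), 3 and 4(a) give (15) for $\ell\ge\ell_1$, if $\ell_1/R$, $\Lambda$ and $\lambda$ are large enough.

*The first step, $\ell=\ell_1$.* Choose $\Lambda R$ larger than the diameter of the region occupied by a cell's particles. For $N\ge3$ the repulsion is then $\lambda N(N-2)/R^2$, which dominates all other terms when $\lambda$ is large. For $N\le2$, use $H_2\ge0$.

The increments of $\lambda$ are summable. Enlarging $C_0$ by a factor 16 covers intermediate values of $\ell$. This proves (14).

For $N>M$, equation (14) gives $H_*\ge cN/\ell^2$ on states supported in $\hat\varrho\le\ell$, for $\ell\ge\ell_0$. A dyadic partition yields $H_*\ge(cN-C)/(\hat\varrho+\ell_0)^2$. Here $c$ and $C$ depend only on $C_0$, so we may have chosen $N_0\ge2C/c$. Lemma 4(a) gives $H_*\ge c_N\mathcal X$ for $N\le N_0$. For larger $N$, the bound follows inductively from (10). ∎

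In particular, $H_*\ge0$. Since $W_*\ge2\lambda\mathcal T$, the repulsion (2) ensures condition (C). For any admissible force,

$$(\lambda+\eta)H\ge\eta H_* .\tag{16}$$

Thus (14) holds for $H$ up to a fixed factor, and Lemma 4(b) applies to $H$ for every $N\ge3$.

## 4. Method: close triples and close pairs in the ground state

From now on the force is admissible, $k_\mu R$ is small, and $k_\mu L$ is large. All constants are independent of $L$, $\mu$ and $a$. We repeatedly use the fact that $\mathcal K-\Omega\ge0$ also holds after particles have been removed. The weighted estimates follow Agmon's method, whose connection with Hardy constants at threshold is developed in Ref. [14].

**Local stability:** Let $n(z,\ell)$ count the particles within distance $\ell$ of $z$.

**Lemma 7.** *For all $z$ and $CR\le\ell\le4/k_\mu$,*

$$\mathcal K-\Omega\ge\ell^{-2}\big(c\,n(z,\ell)-C\big).\tag{17}$$

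*Proof.* Fix a large $A$. For particles in a region of diameter at most $20\ell$, with $\ell\ge C_AR$, we claim

$$H-\mu N\ge A\sum_iy_i-C_A(\ell^{-2}+k_\mu^5\ell^3).\tag{18}$$

Divide $H$ into three equal parts.

1. By (C), the first part controls the terms of $A\sum y_i$ containing $n_i$.
2. By (16) and (14) at length $c\ell/A$, the second part controls the other terms, up to $C_AN/\ell^2$.
3. Put $\nu=\mu+C_A/\ell^2$. By (14) at length $c\nu^{-1/2}$ and the packing bound (13), the third part is at least $\nu N-C\nu^{5/2}\ell^3$.

Together these give (18).

Let $\ell_k=10^k\ell$, and let $Y_k$ be the sum of $y_i$, taken at length $\ell_k$, over $|x_i-z|<\ell_k/2$. Cut with a random ball about $z$ at length $\ell_k$. Use (18) and (12) inside, and $\mathcal K-\Omega\ge0$ outside. We obtain

$$\mathcal K-\Omega\ge\tfrac A4Y_k-CY_{k+1}-C_A(\ell_k^{-2}+k_\mu^5\ell_k^3).$$

At the last $k$ with $\ell_k\le L/100$, instead cut the whole torus with a grid of side between $4\ell_k$ and $8\ell_k$. This gives

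$$\mathcal K\ge(cA-C)\sum_iy_i-C_Ak_\mu^5L^3.\tag{19}$$

Since $\Omega\le0$, the same lower bound holds for $\mathcal K-\Omega$.

Multiply the $k$-th inequality by $10^{-4k}$ and sum. For $A$ large, each negative $Y_{k+1}$ term is absorbed by the next inequality. The remaining sums converge, and $Y_0\ge n(z,\ell/2)/\ell^2$. Rescaling $\ell$ proves (17). ∎

Equation (19) also shows that a ground state $\Psi$ exists and that $P\le Ck_\mu^5$. All expectations below refer to $\Psi$.

**Close triples:** Short-distance exponents are expected to be given by trap energies [12,15]. The next lemma proves the upper bound we need at positive density. Let $\nu_i(\ell)$ count the other particles within distance $\ell$ of $x_i$.

**Lemma 8.** *For $R\le\ell\lesssim1/k_\mu$,*

$$\Big\langle\sum_i\nu_i(\ell)^5\,\mathbf 1(\nu_i(\ell)\ge2)\Big\rangle\lesssim\mathcal N(\ell):=L^3k_\mu^3(k_\mu\ell)^{5-\varepsilon}.\tag{20}$$

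*Proof.* Order the distances from $z$ as $r_1\le r_2\le\cdots$, and put $p_m(\ell)={\rm Prob}(r_m<\ell)$. Use $G=\chi(r_m/\ell)$ in (4) and (17). For $m$ above a fixed $M_1$, this gives

$$p_m(\ell)\le(C/m)\,p_m(2\ell).$$

Choose $M_1$ so that $C/M_1\le2^{-8}$. Iterating up to length $1/k_\mu$, we get

$$\sum_{m\ge M_1}m^5p_m(\ell)\lesssim(k_\mu\ell)^8\tag{21}$$

for $CR\le\ell\le2^{-9}/k_\mu$. Covering a larger ball by balls of this size extends (21) to $\ell\lesssim1/k_\mu$.

Put $2\beta=8-\varepsilon$ and $I_m=\langle(r_m+R)^{-2\beta}\rangle$. By (21), $I_{M_1}\lesssim k_\mu^{2\beta}$. We now descend to $m=3$.

For a set $S$ of $m$ particles, let $\varrho$ be its hyperradius about $z$, and put $\tilde\varrho=\varrho+BR$. Let $t$ be the distance from $z$ to the nearest particle outside $S$. Define

$$G_S=\tilde\varrho^{\,1-\beta}\,[1-\chi(t/2\tilde\varrho)]\,\chi(k_\mu\varrho).$$

For large $B$, the set $S$ does not interact with the other particles on the support of $G_S$. There Lemma 4(b) gives

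$$\mathcal K-\Omega\ge\alpha^2/\tilde\varrho^2-m\mu,$$

and we may choose $\beta-1<\alpha<3$.

Apply (4). The gradient of the power $\tilde\varrho^{1-\beta}$ is absorbed because $\beta-1<\alpha$. The term $m\mu G_S^2$ is absorbed wherever $k_\mu\tilde\varrho$ is small. The first cutoff differs from 1 only where $t\lesssim\tilde\varrho$, and the second only where $\varrho\ge1/k_\mu$. Different sets $S$ have disjoint supports. Summing over them gives

$$I_m\lesssim I_{m+1}+k_\mu^{2\beta}.$$

Hence $p_3(\ell)\lesssim(k_\mu\ell)^{8-\varepsilon}$. Together with (21), this bounds $\langle n(z,2\ell)^6\mathbf 1(n(z,2\ell)\ge3)\rangle$ by the same power. Integrating over $z$ proves (20). ∎

The same moment bound shows that the expected number of pairs with separation $\lesssim1/k_\mu$ is $\lesssim L^3k_\mu^3$.

**Close pairs:** Single out a pair, with relative coordinate $\mathbf r$ and midpoint $X$. Write $\psi$ for $\Psi$ in these variables. It satisfies

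$$(h+\mathcal L+V_\times)\psi=0,\qquad h=-2\Delta_{\mathbf r}+V_{ij},\qquad\mathcal L\ge-2\mu.\tag{22}$$

The operator $\mathcal L$ consists of $-\frac12\Delta_X$, the pair's chemical potentials, and $\mathcal K-\Omega$ for the other particles. It does not act on $\mathbf r$. The potential $V_\times$ couples the pair to the other particles.

For opposite spins put $D\psi=f\nabla_{\mathbf r}(\psi/f)$, so that $\langle\psi,h\psi\rangle=2\|D\psi\|^2$. Thus $D\psi$ measures the deviation of the pair from the zero-energy scattering state.

**Lemma 9.** *Summed over pairs and restricted to $r<R$,*

$$\sum_{\uparrow\downarrow}\|\psi\|^2\lesssim L^3k_\mu^4R,\qquad\sum_{\uparrow\downarrow}\|D\psi\|^2+R^{-2}\sum_{\parallel}\|\psi\|^2\lesssim L^3k_\mu^5(k_\mu R)^{3-2\varepsilon}.\tag{23}$$

*Proof.* Let $t$ be the distance from $X$ to the nearest other particle. Put $\tilde r=r+BR$, with $B$ so large that $V_\times=0$ for $t>\tilde r/2$.

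*Pairs with $r<R$ and $t\le2\tilde r$.* Their norm is controlled by (20). To control their gradient, remove particle $i$, which gives

$$\mathcal K-\Omega\ge-\Delta_i-\mu-K\nu_i(R)/R^2.$$

Use (4) with $G=\chi(\rho_{i,m}/CR)$, and sum over $i$ and $m\ge2$. The result is

$$\sum_i\int(\nu_i(CR)-1)_+|\nabla_i\Psi|^2\lesssim R^{-2}\mathcal N(R).$$

This proves the required bounds for these pairs.

*A local energy bound.* Let $G(r,t)$ be supported in $t>\tilde r/2$. Multiplying (22) by $G^2\bar\psi$ gives

$$\langle G\psi,hG\psi\rangle\le\langle\psi,(|\nabla G|^2+2\mu G^2)\psi\rangle,\tag{24}$$

where the gradient includes all particle coordinates. We use the cutoff

$$\theta=[1-\chi(t/\tilde r)]\,\chi(k_\mu r).$$

Its first factor varies only where three particles lie within distance $C\tilde r$. Summing (20) over dyadic lengths, we get $\sum\|D(\theta\psi)\|^2\lesssim L^3k_\mu^5$.

Write $\theta\psi=f\varphi$. Along each ray, Cauchy–Schwarz gives

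$$|\varphi(r)|^2\le\int_r^{2/k_\mu}u^{-2}\,\int_0^\infty u^2|\partial_r\varphi|^2.$$

Since $\int_0^Ru^2(r)\int_r^{2/k_\mu}u^{-2}\lesssim R/k_\mu$, the first bound in (23) follows.

*The two equations for an isolated pair.* Split $\psi=\psi_s+\psi_\perp$ into its s-wave and its waves $l\ge1$. For equal spins, $\psi_s=0$.

On the waves $l\ge1$ we have $h\ge4/r^2$. On those supported in $r>R$, Hardy's inequality gives $h\ge9/(2r^2)$. Rule (9) then yields $h\ge2\alpha^2/\tilde r^2$ for any $\alpha<3/2$.

For the s-wave, put $\mathsf d=\partial_r-u'/u$ and $w=\mathsf d(r\psi_s)$, so that $\|w\|=\|D\psi_s\|$. The radial part of $h$ is $2\mathsf d^\dagger\mathsf d$. Where $V_\times=0$, applying $\mathsf d$ to (22) gives

$$(2\mathsf d\mathsf d^\dagger+\mathcal L)w=0.$$

This holds weakly, since $\Psi\in H^2$ and $f\in C^{1,1}$. Hardy's inequality in the variable $U(r)=\int_0^ru^2$ gives

$$\|\mathsf d^\dagger v\|^2=\int\frac{|(uv)'|^2}{u^2}\ge\frac14\int\frac{u^4}{U^2}|v|^2.$$

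The bounds on $f$ and the monotonicity of $u$ outside $R$ imply $U\le(r+CR)u^2$. Hence $2\mathsf d\mathsf d^\dagger\ge2\alpha^2/\tilde r^2$ with $\alpha=1/2$.

*The weighted estimate.* Let $Z$ be $\psi_\perp$ or $w$. Apply the analogue of (24) for its equation, with $G=\tilde r^{-\beta}\theta$ and $\beta<\alpha$. The gradient of $\tilde r^{-\beta}$ is absorbed by the Hardy bound. So is $2\mu G^2$, wherever $k_\mu\tilde r$ is small. Both $\|GZ/\tilde r\|^2$ and the relative energy of $GZ$ are therefore at most

$$C\sum_\ell\ell^{-2\beta-2}\|Z\|_\ell^2+Ck_\mu^{2\beta+2}\|Z\|_{\rm out}^2.\tag{25}$$

The sum runs over dyadic $R\le\ell\lesssim1/k_\mu$. The norm $\|\cdot\|_\ell$ is restricted to $\ell\le\tilde r\le2\ell$ and $\tilde r\le t\le2\tilde r$. The last norm is restricted to $r\le2/k_\mu$ and $t\ge\tilde r$.

For $Z=\psi_\perp$, these squared norms, summed over pairs, are $\lesssim\mathcal N(\ell)$ and $\lesssim L^3k_\mu^3$. Choose $2\beta=3-2\varepsilon$. The dyadic sum is dominated by its largest length, and (25) is $\lesssim L^3k_\mu^{2\beta+5}$. Restricting to $r<R$ and $t>2\tilde r$ gives

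$$\sum\big(\|D\psi_\perp\|^2+R^{-2}\|\psi_\perp\|^2\big)\lesssim L^3k_\mu^5(k_\mu R)^{3-2\varepsilon},$$

where the first term is needed only for opposite spins.

For $Z=w$, first use (24) with $1-\chi(2t/\tilde r)$ multiplied by either $\chi(t/4\ell)$ or $\chi(k_\mu r/2)$. It bounds the two summed squared norms by $C\ell^{-2}\mathcal N(\ell)$ and $CL^3k_\mu^5$. Choose $2\beta=1-2\varepsilon$. Then (25) is $\lesssim L^3k_\mu^{2\beta+7}$. On $r<R$ and $t>2\tilde r$,

$$\sum\|w\|^2\lesssim R^{2\beta+2}L^3k_\mu^{2\beta+7}=L^3k_\mu^5(k_\mu R)^{3-2\varepsilon}.$$

This completes the proof. ∎

## 5. Results and the EOS for dilute neutron matter

We prove the theorem by deforming one force into another. Along each path below, $\Omega$ is Lipschitz in the parameter $s$. At almost every $s$, its derivative is $\langle\partial_sH\rangle$ in any ground state. Write

$$\mathcal E=L^3k_\mu^5(k_\mu R)^{3-2\varepsilon}.$$

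**A path at fixed scattering length:** Let $V_0$ and $V_1$ have the same $a$. Their zero-energy solutions agree for $r\ge R$. Define

$$f_s^2=(1-s)f_0^2+sf_1^2,\qquad V_s=2\Delta f_s/f_s.\tag{26}$$

Since $f_s>0$, the potential $V_s$ has no bound state. It has range $R$ and scattering length $a$, and it is bounded by $K_*/R^2$, where $K_*$ depends only on $K$. We now fix $\Lambda$ and $\lambda$ by Proposition 6 with the constant $K_*$.

By (3), the effective range is linear in $s$. In particular, it is constant if its two end values agree.

Starting from the first force, perform the following steps.

1. Add $W_*$ linearly, and then remove the original $W$.
2. Interpolate $V_\parallel$ linearly to its second value.
3. Follow the path (26).
4. Add the second three-body force, and then remove $W_*$.

Conditions (A)–(C) hold along the whole path with uniform constants. Steps 1 and 4 change $\Omega$ by $O(\mathcal E)$, by Lemma 8. Step 2 does the same, by Lemma 9.

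For step 3, put $\kappa=\partial_sf_s/f_s$. This function vanishes for $r\ge R$ and satisfies $|\kappa|+R|\nabla\kappa|\le C$. Dropping the index $s$, we have

$$\partial_sV=2f^{-2}\,{\rm div}(f^2\nabla\kappa).$$

Integration by parts and Lemma 9 give

$$|\partial_s\Omega|=4\Big|\sum_{\uparrow\downarrow}{\rm Re}\int\nabla\kappa\cdot\bar\psi\,D\psi\Big|\lesssim L^3k_\mu^5(k_\mu R)^{1-\varepsilon}.\tag{27}$$

**The zero-range limit:** For every $a\in[-\infty,0)$ and every $R$, there is a square well with scattering length $a$ and depth at most $\pi^2/2R^2$. Combine it with $W_*$ to obtain a reference force at range $R$.

To compare the reference forces at $R/2$ and $R$, first add the repulsion $W_*$ of range $R$ to the former. This changes $\Omega$ by $O(\mathcal E)$, by Lemma 8 at range $R/2$. Both forces are now admissible at range $R$, so the path above applies.

The errors (27) are summable under repeated halving of $R$. The reference pressures therefore converge to a limit $P_0$, and comparison with any admissible force proves part (i).

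**Fixed effective range:** Now suppose that the effective ranges agree. Define the radial vector field

$$\mathbf v=-\frac{\hat{\mathbf r}}{u_s^2}\int_0^r(u_1^2-u_0^2)\,dr'.$$

By (3), it vanishes for $r\ge R$. This is where equality of the effective ranges is used. It also satisfies

$${\rm div}(f^2\mathbf v)=-2f^2\kappa,\qquad|\mathbf v|\le CR,\qquad|\nabla\mathbf v|\le C.$$

The antisymmetric operator $\mathcal A=\mathbf v\cdot\nabla+\frac12{\rm div}\,\mathbf v$ generates a radial shift of the kind used in the unitary correlation operator method [16]. For $\psi=f\varphi$,

$$\mathcal A\psi=f(\mathbf v\cdot\nabla\varphi-\kappa\varphi).$$

A direct calculation gives

$$\begin{aligned}{\rm Re}\langle\mathcal A\psi,h\psi\rangle={}&2\,{\rm Re}\int f^2\,\partial_iv_j\,\partial_j\bar\varphi\,\partial_i\varphi+\int f^2\mathbf v\cdot\nabla|\nabla\varphi|^2\\&-2\int f^2\kappa|\nabla\varphi|^2-\int f^2\nabla\kappa\cdot\nabla|\varphi|^2,\end{aligned}$$

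where $i,j$ are now summed Cartesian indices. The second and third terms cancel after integration by parts. The last term is $\frac12\int\partial_sV|\psi|^2$.

Since $\mathcal A$ is antisymmetric and commutes with $\mathcal L$, we have ${\rm Re}\langle\mathcal A\psi,\mathcal L\psi\rangle=0$. Equation (22) therefore gives the exact identity

$$\partial_s\Omega=-\sum_{\uparrow\downarrow}{\rm Re}\Big[4\int\partial_iv_j\,\overline{(D\psi)_j}\,(D\psi)_i+2\langle\mathcal A\psi,V_\times\psi\rangle\Big].\tag{28}$$

The first term is $O(\mathcal E)$ by Lemma 9. In the second term, $|\mathcal A\psi|\lesssim R|D\psi|+|\psi|$. Moreover, $|V_\times|\lesssim\nu^2\mathbf 1(\nu\ge2)/R^2$, where $\nu$ counts the neighbors of one member of the pair within distance $CR$. Its integrand is thus bounded by

$$C\big(|D\psi|^2+R^{-2}\nu^4\mathbf 1(\nu\ge2)|\psi|^2\big)\,\mathbf 1(r<R).$$

Lemmas 8 and 9 show that this term is also $O(\mathcal E)$.

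Integrate over $s$, divide by $L^3$, and rename $\varepsilon$. This proves part (ii). ∎

**The energy per neutron:** For balanced matter, the energy density is $e(n)=\sup_\mu[\mu n-P(\mu)]$, with $k_F=(3\pi^2n)^{1/3}$. Equation (19) and a free Fermi sea as trial state give

$$ck_\mu^5\le P\le Ck_\mu^5$$

for small $k_\mu R$. By convexity, the supremum can be restricted to $\mu\le Ck_F^2$. The theorem therefore carries over to the energy.

Let $f_{\mathcal E}$ denote the energy in units of the free-gas energy, as in Ref. [1]. For small $k_FR$, every admissible force satisfies

$$f_{\mathcal E}=f_0\Big(\frac1{k_Fa}\Big)+O\big((k_FR)^{1-\varepsilon}\big),\tag{29}$$

where $f_0$ here is the Legendre transform of $P_0$ in the same units. It depends only on $k_Fa$ by scaling. Any two admissible forces with equal $a$ and $r_e$ satisfy

$$f_{\mathcal E}-f_{\mathcal E}'=O\big((k_FR)^{3-\varepsilon}\big).\tag{30}$$

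Equation (29) bounds the error of the zero-range conversion in Ref. [1]. Equation (30) justifies the two-parameter EOS postulated there, through *second* order in the range. It goes one order beyond the first-order relation of Ref. [2]. To this accuracy, the shape of the well, the equal-spin force and the three-body force are all irrelevant. Any admissible simulator or model with the correct $1/k_Fa$ and $k_Fr_e$, and a range of the same order, gives the same EOS.

**Sharpness of the power:** The theorem includes the fully polarized gas, for which $\mu_\downarrow=-\infty$. A nonzero repulsive $V_\parallel$ raises its energy by a relative amount at least $c(k_FR)^3$ at low density [7], and $W\ge0$ can only raise it further. With $V_\parallel=0$, the free Fermi sea shows that the relative shift is $O((k_FR)^4)$. These two forces can have identical $a$ and $r_e$. No power above 3 is therefore possible in part (ii).

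**Limits of the result:** The constants have not been evaluated, so (29) and (30) do not give numerical error bars at a specified neutron density. Condition (C) is proved when the three-body repulsion is at least $W_*$. For a given nuclear force with weaker repulsion, it remains a hypothesis. Tensor forces, spin–orbit forces and infinite-range tails are not covered. Real $^6$Li atoms have deep molecular states, so identifying their metastable EOS with $P_0$ remains the usual physical assumption. We make no claim about the pairing gap.

## 6. Summary

We proved that the zero-temperature EOS of resonant spin-1/2 fermions is determined by the scattering length and the effective range, up to relative order $(k_FR)^{3-\varepsilon}$. The result holds in the thermodynamic limit, for all negative scattering lengths including unitarity, and for all admissible central forces. The scattering length alone determines the EOS up to order $(k_FR)^{1-\varepsilon}$.

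The proof uses a local stability inequality to transfer few-body Hardy bounds to the many-body ground state. An exact pair identity then shows that a change of force at fixed $a$ and $r_e$ acts only through close triples and deviations from zero-energy scattering. A simulator that controls $a$ and $r_e$ independently would thus capture both the first- and second-order range effects in dilute neutron matter.
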